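# Vanishing viscosity with vanishing force reaches every Euler flow with nonincreasing energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the torus of any dimension $d\ge2$, we determine all inviscid limits of smooth Navier–Stokes solutions whose initial data converge in $L^2$ and whose forces tend to zero in $L^1_tL^2_x$. They are exactly the measure-valued solutions of the unforced Euler equations with nonincreasing energy. The viscous dissipation can be prescribed as well. In particular, every weak Euler solution with nonincreasing energy is a strong limit of this kind. We also prove that any two ideal flows with equal energy and momentum can be joined by an arbitrarily small force.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. All tori carry normalized measure, and $\|\cdot\|$ is the $L^2$ norm. On $\mathbb T^d$, $d\ge2$, consider

$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \operatorname{div}u=0. \tag{NS}$$

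### Previous results

DiPerna and Majda [DM] showed that Leray solutions generate measure-valued Euler solutions as $\nu\to0$. The converse problem asks which Euler solutions arise in this way. Gallenmüller [G] records it as open, and proposes low Mach number limits, together with inviscid limits, as a way to discard unphysical solutions. Selection does occur when a Lipschitz solution exists [BDS], and for unforced shear flows [BTW].

The known general converses use weak solutions built by convex integration as approximants.

- Székelyhidi and Wiedemann [SW] generate every measure-valued solution by weak Euler solutions.
- Buckmaster and Vicol [BV] obtain Hölder continuous Euler flows as limits of weak Navier–Stokes solutions, which are not known to be Leray–Hopf.
- Chen, Vasseur, Wang and Yu [CVWY] obtain weak Euler solutions as low Mach limits of weak compressible solutions.

For smooth Navier–Stokes solutions there are examples of anomalous dissipation [BD, BCCDS, C, JS, CP]. Their limits are specially built flows driven by a nonzero force. As noted in [CP], the Euler flows produced by convex integration were not known to be limits of physical Navier–Stokes solutions.

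Shnirelman [Sh1] introduced control of an ideal fluid by forces small in $L^1_tL^2_x$. He showed that parallel flows in a channel with equal energy and momentum can be joined. He also announced a controllability theorem on $\mathbb T^2$ in the uniform norm [Sh2], of which I know no published proof.

### New results

Let $\mathcal F$ be the space of continuous $h:\mathbb R^d\to\mathbb R$ for which $h(a)/(1+|a|^2)$ extends continuously to the radial compactification of $\mathbb R^d$. Its norm is $\sup|h(a)|/(1+|a|^2)$, and $h^\infty$ denotes the values of the extension at infinity.

A generalized Young measure $Y$ consists of an oscillation measure $\mu_{t,x}$, a concentration measure $m_t\,dt$, and a concentration angle measure $\mu^\infty_{t,x}$; see [SW]. Put

$$Y_t(h)=\mu_{t,x}(h)\,dx+\mu^\infty_{t,x}(h^\infty)\,m_t,\qquad E(t)=\tfrac12Y_t(|a|^2)(\mathbb T^d).$$

We always assume $E\in L^\infty(0,T)$. A family $u^\nu$ *generates* $Y$ if $h(u^\nu)\,dx\,dt\rightharpoonup Y_t(h)\,dt$ on $[0,T]\times\mathbb T^d$ for all $h\in\mathcal F$.

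We call $Y$ a *measure-valued Euler solution with datum $u_0$* if $Y_t(a)$ is divergence free and

$$\int_0^T\!\!\int \big(\partial_t\psi\cdot Y_t(a)+\nabla\psi:Y_t(a\otimes a)\big)\,dt=-\int\psi(0)\cdot u_0\,dx$$

for all divergence-free $\psi\in C_c^\infty([0,T)\times\mathbb T^d)$. Weak solutions are the case $\mu=\delta_u$, $m=0$.

**Theorem A.** *Let $d\ge2$ and let $u_0\in L^2(\mathbb T^d)$ be divergence free. Let $Y$ be a generalized Young measure and $\mathcal D$ a nonnegative measure on $[0,T)\times\mathbb T^d$. The following are equivalent.*

*(a) $Y$ is a measure-valued Euler solution with datum $u_0$, and*
$$E(t)+\mathcal D([0,t]\times\mathbb T^d)=\tfrac12\|u_0\|^2\quad\text{for a.e. }t. \tag{1.1}$$

*(b) For all small $\nu>0$ there are solutions $(u^\nu,p^\nu,f^\nu)\in C^\infty([0,T]\times\mathbb T^d)$ of (NS) which generate $Y$ as $\nu\to0$ and satisfy*
$$\|u^\nu(0)-u_0\|\to0,\qquad \int_0^T\|f^\nu\|\,dt\to0,\qquad \nu|\nabla u^\nu|^2\rightharpoonup\mathcal D .$$
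*The last limit is tested against $C_c([0,T)\times\mathbb T^d)$.*

*In (b), the data $u^\nu(0)$ may be any prescribed smooth divergence-free family converging to $u_0$. If (a) holds with $\mathcal D=0$, then $Y$ is also generated by smooth solutions with $\nu=0$ whose data and forces converge in the same way.*

A measure $\mathcal D$ satisfying (1.1) exists exactly when $E$ is essentially nonincreasing and at most $\frac12\|u_0\|^2$. This is what we mean by *nonincreasing energy*. Limits of Leray–Hopf solutions obeying the strong energy inequality also have this property, so allowing them gives no further Young measures.

**Corollary B.** *Every weak Euler solution $u\in L^\infty_tL^2_x$ with nonincreasing energy is the limit in $L^q_tL^2_x$, for all $q<\infty$, of smooth solutions of (NS) with $\nu\to0$, $u^\nu(0)\to u_0$ in $L^2$, and $f^\nu\to0$ in $L^1_tL^2_x$.*

This applies to the dissipative $C^{1/3-}$ flows of [BDSV], and gives anomalous dissipation with vanishing force. It also applies to the wild solutions from the flat vortex sheet [Sz]. Thus arbitrarily small forces destroy the selection proved in [BTW].

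For the next result, let $\bar u$ be the spatial mean of $u$, and put $\sigma(u)=\|u-\bar u\|$.

**Theorem C.** *Let $u_0,u_1$ be smooth divergence-free fields on $\mathbb T^d$, $d\ge2$. Over all $T>0$ and all smooth solutions of (NS) with $\nu=0$, $u(0)=u_0$ and $u(T)=u_1$,*
$$\inf\int_0^T\|f\|\,dt=\Big(|\bar u_0-\bar u_1|^2+|\sigma(u_0)-\sigma(u_1)|^2\Big)^{1/2}.$$
*In particular, the infimum vanishes exactly when the two fields have the same momentum and energy.*

**Low Mach limits.** Theorem A transfers to the isentropic system of [G], with pressure $\rho^\gamma/\varepsilon$. Given a smooth solution $(u,p,f)$ of (NS), set
$$\rho=(c_\varepsilon(t)+\varepsilon p)^{1/\gamma},\qquad \rho u_\varepsilon=u-\nabla\Delta^{-1}\partial_t\rho,$$
where $c_\varepsilon$ is chosen so that $\int\rho=1$. Then $(\rho,u_\varepsilon)=(1,u)+O(\varepsilon)$ in every $C^k$. The continuity equation holds exactly, and the momentum equation holds with force $f+O(\varepsilon)$. Taking $\varepsilon=\varepsilon(\nu)$ small enough, every $Y$ in (a) is therefore a joint low Mach and inviscid limit of smooth compressible flows with vanishing force.

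**Scope.** The problem with $f^\nu\equiv0$ is not settled here. Our forces depend on the target and are concentrated in time, and we claim no uniform bound on the pressure or on $\|u^\nu\|_{L^3}$.

The space $L^1_tL^2_x$ is the natural force space for the energy inequality. For $d=2$, Corollary B becomes false if it is replaced by $L^2_tL^2_x$, because strong limits then conserve energy [JLLN]. Conversely, Corollary B shows that the theorem of [JLLN] fails for forces converging only in $L^1_tL^2_x$.

### Method

We store the energy of a Reynolds stress in a shear wave of frequency $\lambda\sim\nu^{-1/2}$. The direction of the wave sets the stress, its skewness sets the energy flux, and its roughness sets the dissipation. The wave keeps the required shape only briefly, so we repeatedly exchange it for another wave with the same energy density.

The main point is that these exchanges need arbitrarily little force, and take time $O(1/\lambda)$. This rests on a scattering process that changes the profile of a shear (§3) and an explicit motion that changes its direction (§5).

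The wave calculus is large-amplitude one-phase geometric optics; compare [Ch]. The scattering process uses the classical Kelvin–Orr mechanism. Proposition 5 is a version with parameters of Shnirelman's theorem, and the use of transpositions of steps is his idea. Section 7 follows the strategy of [SW]. All these steps are proved below.

## 2. Paths, cost and waves

### Frames

We need flat tori that depend on a parameter. A *frame* consists of a parameter torus $\Omega$, possibly a point, and smooth maps $\xi_1,\dots,\xi_r:\Omega\to\mathbb R^d$ that are everywhere linearly independent. On $X=\Omega\times\mathbb T^r$, with points $x=(\omega,y)$, set
$$\nabla=\sum_i\xi_i(\omega)\partial_{y_i}.$$
Vector fields take values in $\mathbb R^d$, and norms are taken on $X$. The usual calculus identities hold because $\omega$ is never differentiated. The *standard frame* is $\mathbb T^d$ with its usual gradient. A frame is *planar* if $r=2$, and its *plane* is $\operatorname{span}(\xi_1,\xi_2)$.

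For $l\in\mathbb Z^r$ put $\xi^l=\sum l_i\xi_i$. A *phase* is a function $\varphi=l\cdot y+\psi(x)$, with $\psi$ smooth on $X$ and $\nabla\varphi$ nowhere zero. For a phase or a tuple of phases, and an integer $\lambda$, write
$$W[\varphi](x)=W(x,\lambda\varphi(x)).$$
Brackets $\langle\cdot\rangle$ denote the average over the periodic variables $\theta$ of $W(x,\theta)$. If the phases have independent gradients and $W$ is continuous, then
$$\int W[\varphi]\,dx\to\int\langle W\rangle\,dx\qquad(\lambda\to\infty). \tag{2.1}$$
This follows by trigonometric approximation and integration by parts.

### Cost

A *path* is a finite sequence of smooth pairs $(u,p)$, with $\operatorname{div}u=0$, on consecutive closed time intervals. Its *residual* is $\partial_tu+u\cdot\nabla u+\nabla p-\nu\Delta u$. Its *cost* is the $L^1_tL^2_x$ norm of the residual plus the $L^2$ norms of the jumps of $u$. For a path *from $U$ to $V$*, we also count an initial jump from $U$ and a final jump to $V$.

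Jumps between smooth divergence-free fields can be removed. Extend the two sides smoothly and interpolate with a monotone time cutoff over a short interval. The time derivative of the cutoff contributes the size of the jump plus $o(1)$, and all other terms contribute $o(1)$. The fields and their gradients stay bounded as the interval shrinks. So a path between smooth divergence-free fields yields a smooth solution of (NS) with those endpoints, whose force exceeds the cost by arbitrarily little.

Let $H$ be the $L^2$ closure of the smooth divergence-free fields with zero $y$-mean. Each such smooth field equals $\operatorname{div}B$ for the smooth antisymmetric matrix $B_{ij}=\Delta^{-1}(\partial_ju_i-\partial_iu_j)$.

For $U,V\in H$, let $c(U,V)$ be the infimum of the costs of paths in $H$ from $U$ to $V$, with $\nu=0$ and arbitrary duration. Write $U\to V$ if $c(U,V)=0$. We have
$$c(U,V)\le\|U-V\|,\qquad c(U,W)\le c(U,V)+c(V,W).$$
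Hence $c$ is continuous, and the relation $\to$ is transitive and closed in $L^2$.

A *shear* is an $L^2$ field $e(\omega)g(\omega,l\cdot y)$ with $l\neq0$, $|e|=1$, $e\cdot\xi^l=0$ and $\langle g\rangle=0$. Its *energy density* is $\frac12\langle g^2\rangle(\omega)$. Shears are $L^2$ limits of smooth steady solutions in $H$.

**Lemma 1 (locality).** *Let $\Omega_1,\dots,\Omega_N$ be a measurable partition of $\Omega$. If $U_i\to V_i$ and each $V_i$ is a shear, then $\sum1_{\Omega_i}U_i\to\sum1_{\Omega_i}V_i$.*

*Proof.* Choose paths $(u_i,p_i)$ of cost less than $\varepsilon$ whose last pieces are steady. Prolong them to a common duration, and call their residuals $f_i$. Take smooth $0\le\chi_i(\omega)\le1$ with disjoint supports, converging a.e. to $1_{\Omega_i}$. The path $\sum\chi_i(u_i,p_i)$ has residual
$$\sum_i\big(\chi_if_i+(\chi_i^2-\chi_i)u_i\cdot\nabla u_i\big).$$
Its limiting cost is at most $N\varepsilon$. ∎

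If $l,l'$ are independent, a path on the planar frame $(\xi^l,\xi^{l'})$ gives a path of equal cost on $X$, by substituting $(l\cdot y,l'\cdot y)$.

### Waves

Let $v,p$ be smooth with $\operatorname{div}v=0$, and put $D_t=\partial_t+v\cdot\nabla$. Let $\varphi$ be a phase with $D_t\varphi=0$. Put $\xi=\nabla\varphi$, and let $\Pi$ be the orthogonal projection onto $\xi^\perp$.

Let $W(t,x,\theta)$, $\theta\in\mathbb T$, be smooth with $\langle W\rangle=0$ and $W\cdot\xi=0$. Write $I$ for the mean-zero primitive in $\theta$. For $\kappa\ge0$ define

$$\begin{aligned}
N&=W\cdot\nabla W-(\operatorname{div}IW)W_\theta,\\
M&=\partial_tv+\operatorname{div}(v\otimes v+\langle W\otimes W\rangle)+\nabla p,\\
G&=D_tW+W\cdot\nabla v+N-\langle N\rangle-\kappa|\xi|^2W_{\theta\theta}.
\end{aligned}$$

Integration by parts in $\theta$ gives $\langle N\rangle=\operatorname{div}\langle W\otimes W\rangle$ and

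$$\langle W\cdot G\rangle=\tfrac12D_t\langle|W|^2\rangle+\langle W\otimes W\rangle:\nabla v+\tfrac12\operatorname{div}\langle|W|^2W\rangle+\kappa|\xi|^2\langle|W_\theta|^2\rangle. \tag{2.2}$$

**Lemma 2.** *Let $\lambda\to\infty$ and $\nu\lambda^2\to\kappa$. On a compact time interval there are smooth paths $u_\lambda$, with the same $y$-mean as $v$, such that, uniformly,*
$$u_\lambda=v+W[\varphi]+O(\lambda^{-1}),\qquad \nabla u_\lambda=\lambda W_\theta[\varphi]\otimes\xi+O(1),$$
*and the residual is $M+(\Pi G)[\varphi]+o(1)$.*

*Proof.* Put $B=(IW\otimes\xi-\xi\otimes IW)/|\xi|^2$ and
$$u_\lambda=v+\lambda^{-1}\operatorname{div}(B[\varphi])=v+W[\varphi]+\lambda^{-1}(\operatorname{div}B)[\varphi].$$
This field is divergence free because $B$ is antisymmetric. Since $\nabla\xi$ is symmetric, $\xi\cdot\operatorname{div}B=-\operatorname{div}IW$.

The terms of order $\lambda$ in the residual vanish because $D_t\varphi=0$ and $W\cdot\xi=0$. With pressure $p$, the terms of order one are $M+G[\varphi]$. As $\langle G\rangle=0$, adding the pressure $-\lambda^{-1}\big(I(G\cdot\xi)/|\xi|^2\big)[\varphi]$ removes the component of $G$ along $\xi$. ∎

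## 3. Changing the profile of a shear

Work on a planar frame, with $\nu=\kappa=0$. Write
$$\xi_2=qn,\qquad \xi_1=ae+bn,$$
where $e,n$ are orthonormal and $q,a>0$. All of these depend only on $\omega$. On functions of $(\omega,y_2)$ we have $\nabla=n\partial_z$, where $\partial_z=q\partial_{y_2}$.

Given $\zeta(t,\omega,y_2)$ and a function $m(t,\omega,y_2,\theta)$ with $\langle m\rangle=0$, set

$$v=\zeta_te,\quad \varphi=y_1-a\zeta,\quad s=\zeta_z-\frac ba,\quad w=\frac m{1+s^2},\quad W=w(se+n). \tag{3.1}$$

Then $D_t\varphi=0$ and $\nabla\varphi=a(e-sn)\perp W$. With $p=-\langle w^2\rangle$, substitution gives

$$M=\big(\zeta_{tt}+\partial_z(s\langle w^2\rangle)\big)e,\qquad (se+n)\cdot G=m_t+Q(s,m). \tag{3.2}$$

Here $Q(s,m)$ is obtained by subtracting the $\theta$-mean from
$$(1+s^2)\big(ww_z-(Iw_z)w_\theta\big)+ss_zw^2 .$$
Since $G$ lies in the plane, $|\Pi G|\le|m_t+Q|$. Identity (2.2) becomes

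$$\partial_t\frac{\langle m^2\rangle}{2(1+s^2)}+s\langle w^2\rangle\zeta_{tz}+\partial_z\frac{\langle m^3\rangle}{2(1+s^2)^2}=\langle w(m_t+Q)\rangle. \tag{3.3}$$

In this section we identify a profile $U(y_2)$ with the shear $U(y_2)e$.

**Lemma 3 (scattering).** *Let $U\in L^2(\mathbb T)$ have mean zero, and suppose it is smooth with $U'\ne0$ on an open arc $J$. Let $\psi\in C_c^\infty(J)$ satisfy $\int\psi=\int U\psi=0$. Then*
$$c(U,U+h\psi)=O(h^{4/3})\qquad(h\downarrow0).$$

*Proof.* The two orthogonality conditions give a smooth $F(\omega,y_2)$, compactly supported in $J$, with $\partial_z(F_z/U_z)=\psi$. Choose $\chi\in C_c^\infty(J)$ equal to one on its support, and put
$$\Gamma=\chi\cos\theta+\frac{16|U_z|F}{3\pi}\cos2\theta,\qquad\text{so that}\qquad \langle\Gamma^3\rangle=\frac{4|U_z|F}{\pi}.$$

All perturbations below are supported in a fixed compact subarc $J'$, and all constants depend on $U$ only through its restriction to $J'$. By continuity of $c$, we may assume that $U$ is smooth on $\mathbb T$.

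Let $\eta=h^{1/3}$ and $s_0=tU_z-b/a$ for $t\in\mathbb R$. On $J'$, the quantity $1+s_0^2$ is comparable to $1+t^2$. Thus $Q(s_0,\cdot)$ is a quadratic expression whose coefficients are $O((1+t^2)^{-1})$. This estimate, and those that follow, hold with any fixed number of $z$ and $\theta$ derivatives.

Define
$$m_1=\eta\Gamma,\qquad m_{i+1}=m_1-\int_{-\infty}^tQ(s_0,m_i)\,dt',\qquad m=m_3 .$$
Then $m_2-m_1=O(\eta^2)$ and $m_3-m_2=O(\eta^3)$. Consequently
$$m_t+Q(s_0,m)=Q(s_0,m_3)-Q(s_0,m_2)=O\big(\eta^4(1+t^2)^{-1}\big). \tag{3.4}$$

The corresponding stress is
$$\Sigma=\frac{s_0\langle m^2\rangle}{(1+s_0^2)^2}=O\big(\eta^2(1+|t|)^{-3}\big).$$
Apply (3.3) with $\zeta=tU$ and integrate over $t\in\mathbb R$. Since $\int(1+s_0^2)^{-2}dt=\pi/(2|U_z|)$, we obtain
$$U_z\int_{\mathbb R}\Sigma\,dt=-\eta^3F_z+O(\eta^4).$$
It follows that
$$\widetilde U(t)=U-\partial_z\int_{-\infty}^t\Sigma\,dt'$$
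tends to $U$ as $t\to-\infty$, and to $U+\eta^3\psi+O(\eta^4)$ as $t\to+\infty$.

Now use (3.1) with the same $m$ and with $\zeta=\int_0^t\widetilde U\,dt'$. We have $s-s_0=O(\eta^2|t|)$. Replacing $s_0$ by $s$ therefore changes both $Q$ and the stress by $O(\eta^4(1+t^2)^{-1})$. By (3.2) and (3.4),
$$|M|+|\Pi G|\le C\eta^4(1+t^2)^{-1},\qquad |W|\le C\eta(1+|t|)^{-1}.$$
Apply Lemma 2 on $[-L,L]$. Let $\lambda\to\infty$ and then $L\to\infty$. This gives $c(U,U+\eta^3\psi)\le C\eta^4$. ∎

**Lemma 4.** *Let $U,V\in L^2(\mathbb T)$ have mean zero and equal norms. Suppose they agree outside an open arc $J$ and each is monotone on $J$. Then $U\to V$.*

*Proof.* The two functions have the same mean and variance on $J$. We may assume the variance is positive.

Suppose first that they are monotone in the same direction. By approximation, assume they are smooth on $J$ with nonvanishing derivatives. Interpolate linearly on $J$, and rescale about the mean to keep the variance fixed. This gives a $C^1$ curve $U_r$ in $L^2$, $0\le r\le1$, with $U_r'\ne0$ on $J$.

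Its tangent $\partial_rU_r\in L^2(J)$ is orthogonal to $1$ and $U_r$. Functions in $C_c^\infty(J)$ with these two orthogonality properties are dense among all functions with them. Lemma 3 therefore gives $c(U_r,U_{r+h})=o(h)$ for each $r$. The continuous function $r\mapsto c(U,U_r)$ has nonpositive upper right derivative everywhere, so it vanishes.

It remains to reverse the direction of monotonicity. Write $J=(0,\ell)$, let $U$ be nondecreasing, and measure values from its mean on $J$. Fix $0<\delta\ll\rho<\ell$. The case just proved allows the following three replacements, each preserving mean and variance on the interval concerned.

1. On $(0,\ell)$, pass to the nondecreasing two-valued function with its jump at $\delta$. Its value on $(\delta,\ell)$ is $O(\sqrt\delta)$.
2. On $(0,\rho)$, pass to the nondecreasing two-valued function with its jump at $\rho-\delta$. As $\delta\to0$, its lower value tends to $0$ and its upper value to $+\infty$.
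3. The profile is now nonincreasing on $(\rho-\delta,\ell)$. Replace it there by a decreasing affine function.

Let $\delta\to0$ and then $\rho\to0$. The result converges in $L^2(J)$ to the decreasing affine function with the original mean and variance. The first case completes the argument. The opposite reversal is symmetric. ∎

**Proposition 5.** *On a planar frame, any two shears $g(\omega,y_2)e$ and $\tilde g(\omega,y_2)e$ with equal energy densities satisfy $ge\to\tilde ge$.*

*Proof.* First let the profiles be independent of $\omega$. Lemma 4 allows us to transpose two adjacent steps of a step function. So every step function can be joined, in both directions, to its nondecreasing rearrangement on $(0,2\pi)$. Lemma 4 also joins any two such rearrangements with mean zero and equal norms. Density gives the claim for all profiles independent of $\omega$.

In general, approximate $\omega\mapsto(g,\tilde g)$ by simple functions whose values are pairs of equal norm, and apply Lemma 1. ∎

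## 4. Following a prescribed mean flow

We first show that a cheap path can be performed at small scales in a short time.

Let $v$ be smooth and divergence free on a frame $X$, for $t\ge t_0$ near $t_0$. Let $\varphi=(\varphi_1,\dots,\varphi_{r'})$ be phases transported by $v$, with independent gradients at $t_0$. The *derived frame* has parameter torus $X$ and vectors $\nabla\varphi_i(t_0,x)$.

**Lemma 6 (insertion).** *Let $U,V$ be smooth, with $U\to V$ on the derived frame, and let $\varepsilon>0$. There is $S>0$ with the following property. For each fixed $S_0\ge0$, and $\nu=O(\lambda^{-2})$, there are paths on*
$$[t_0+S_0/\lambda,\ t_0+(S_0+S)/\lambda]$$
*from $v+U[\varphi]$ to $v+V[\varphi]$ whose costs have upper limit at most $\varepsilon$. They have the same $y$-mean as $v$ and satisfy $|u_\lambda|\le C$ and $|\nabla u_\lambda|\le C\lambda$.*

*Proof.* Take a path $(u,P)(s,x,\theta)$, $0\le s\le S$, from $U$ to $V$ of cost less than $\varepsilon$. Call its residual $f$, and let $B$ be its antisymmetric potential on the derived frame. With $s=\lambda(t-t_0)-S_0$, put
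$$u_\lambda=v+\lambda^{-1}\operatorname{div}(B[\varphi]),\qquad p_\lambda=P[\varphi].$$
Since $D_t\varphi=0$ and $\nabla\varphi(t)=\nabla\varphi(t_0)+O(\lambda^{-1})$, we have $u_\lambda=v+u[\varphi]+O(\lambda^{-1})$, and the residual is $\lambda f[\varphi]+O(1)$.

The time interval has length $S/\lambda$, and
$$\lambda\varphi(t)=\lambda\varphi(t_0)+(S_0+s)\partial_t\varphi(t_0)+O(\lambda^{-1}).$$
By (2.1) and dominated convergence, the cost, including jumps, converges to that of $(u,P)$. ∎

A *plan* on a compact time interval consists of the following smooth data:

- a divergence-free field $v$ and a pressure $p$;
- scalars $k>0$, $F$ and $D$, where either $D>0$ or $D\equiv0$;
- a unit vector field $e$ and phases $\varphi^t$ with $e\cdot\nabla\varphi^t=0$.

We use two types of plan.

**Type I.** The frame is standard, $e$ is constant, and $\varphi^t=l\cdot x$.

**Type II.** The frame is planar, $v$ and $e$ lie in its plane, and $\varphi^t$ is transported by $v$.

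The *defect* of a plan is $\mathfrak d=\sup|r_1|+2\sup(|r_2|/\sqrt k)$, where
$$\begin{aligned}
r_1&=\partial_tv+\operatorname{div}(v\otimes v+2k\,e\otimes e)+\nabla p,\\
r_2&=D_tk+2k\,e\otimes e:\nabla v+\operatorname{div}(Fe)+D .
\end{aligned}$$

If $D\equiv0$ we take $\kappa=\nu=0$. If $D>0$ we take any sufficiently small $\kappa>0$. In either case there is a smooth $g(t,x,\theta)$ with

$$\langle g\rangle=0,\qquad\langle g^2\rangle=2k,\qquad\langle g^3\rangle=2F,\qquad\kappa|\nabla\varphi^t|^2\langle g_\theta^2\rangle=D. \tag{4.1}$$

To construct it, choose $g_1\in C_c^\infty(1,2)$ with $\langle g_1\rangle=0$, $\langle g_1^2\rangle=1$, and $\Lambda=\langle g_1^3\rangle$ large. Let $g_2=g_1(\cdot-1)$, and let $g_3\in C_c^\infty(-1,1)$ be odd with $\langle g_3^2\rangle=1$. For $\theta\in(-\pi,\pi)$ and $0<\ell<1$, set
$$g=\sqrt k\,\big(g_1\cos\vartheta-g_2\sin\vartheta+\ell^{-1/2}g_3(\theta/\ell)\big).$$
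The first two conditions hold, and
$$\langle g^3\rangle=\Lambda k^{3/2}(\cos^3\vartheta-\sin^3\vartheta),\qquad \langle g_\theta^2\rangle=k\big(\langle g_1'^2\rangle+\ell^{-2}\langle g_3'^2\rangle\big).$$
For large $\Lambda$, the third condition determines a smooth $\vartheta(t,x)$ near $\pi/4$. For small $\kappa>0$, the fourth then determines a smooth $\ell(t,x)\in(0,1)$. If $D\equiv0$, take $\ell=1/2$.

**Lemma 7 (one step).** *Fix a plan, $\kappa$ and $g$. Let $t_1=t_0+\tau$ with $\tau$ small, and let $\varphi$ be the phase transported from $\varphi^{t_0}$. There is a smooth $W^+=e^+(x)g^+(x,\theta)$ with*
$$|e^+|=1,\qquad e^+\perp\nabla\varphi(t_1),\qquad\langle g^+\rangle=0,\qquad\langle(g^+)^2\rangle=2k(t_1),$$
*and there are paths on $[t_0,t_1]$ from $v(t_0)+(eg)(t_0)[\varphi^{t_0}]$ to $v(t_1)+W^+[\varphi(t_1)]$ whose costs have upper limit at most $\mathfrak d\tau+C\tau^2$.*

*These are the paths of Lemma 2 for a profile $W=eg+O(\tau)$, with the same estimate for $W_\theta$. The constants are independent of $t_0$ and $\tau$.*

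*Proof.* Let $W_0=(eg)(t_0)$. Let $G_0$ be the expression $G$ for $W_0$ at time $t_0$, with $\partial_tW$ omitted. Put
$$Z=-\Pi(t_0)G_0,\qquad W(t)=\Pi(t)\big(W_0+(t-t_0)Z\big).$$
Since $\Pi(\partial_t\Pi)\Pi=0$, at $t_0$ we have $\Pi G=0$. We also have $M=r_1$ there. Hence $|M|+|\Pi G|\le\sup|r_1|+C\tau$ on the step.

Let $\tilde k=\frac12\langle|W|^2\rangle$. At $t_0$, equations (2.2) and (4.1) give $\tilde k=k$ and $\partial_t\tilde k=\partial_tk-r_2$. Therefore
$$|\tilde k-k|(t_1)\le\tau|r_2(t_0)|+C\tau^2 .$$

For type II, $W(t_1)$ lies in the plane and is orthogonal to $\nabla\varphi$, so its direction is independent of $\theta$.

For type I, all terms of $G_0$ are parallel to $e$ except $g\,(e\cdot\nabla)v$. Thus $Z=he+g\beta(x)$, with $\langle h\rangle=0$ and $\beta=-\Pi(t_0)(e\cdot\nabla)v$. Consequently
$$W(t_1)=(g+\tau h)\,\Pi(t_1)(e+\tau\beta)+O(\tau^2),$$
where $g$ is evaluated at $t_0$. Discard the $O(\tau^2)$ term.

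In both cases, multiply by a function of $x$ to make the energy density exactly $k(t_1)$. This defines $W^+$. The total change, measured in $L^2_\theta$, is at most $2\tau|r_2|/\sqrt k+C\tau^2$. Lemma 2 and (2.1) finish the proof. ∎

**Running a plan.** Divide its time interval, of length $L$, into steps of length at most $\tau$. Suppose that at each grid time $t_1$, one or two applications of Lemma 6 convert $W^+$ into the starting wave $(eg)(t_1)$ of the next step.

Use these conversions in place of the first $O(1/\lambda)$ time units of that step. The inserted path ends with the same transported phase as the step, so the two match up to $O(1/\lambda)$.

The conversions are chosen after the number of steps is fixed, so their total cost can be made less than $\tau$. The full path then satisfies
$$\limsup_{\lambda\to\infty}\text{cost}\le L\mathfrak d+C\tau. \tag{4.2}$$
The order of choices is: the plan, then $\kappa$ and $g$, then $\tau$, then the conversions, and finally $\lambda$.

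## 5. Changing the direction of a shear

**Proposition 8.** *On a planar frame, let $U$ and $V$ be shears with values in the plane, with phases $y_1$ and $y_2$ respectively, and with equal energy densities. Then $U\to V$.*

*Proof.* Use the notation of §3, and let $e'$ be a smooth unit vector in the plane orthogonal to $\xi_1$. By Proposition 5, applied to each of the two phases, and by Lemma 1, it suffices to prove
$$A\sin y_1\,e'\to A\sin y_2\,e$$
for constant $A>0$.

Fix $0<\delta<1$ and put $\beta=2(1+b^2/a^2)$. Define $\alpha(t,\omega)$ and $\rho(t,\omega)>0$ by
$$\alpha_t=qA\Big(\frac{\alpha^2+\delta^2\beta}{\alpha^2+\beta}\Big)^{1/2},\qquad\alpha(0)=0,\qquad\rho=\frac{A^2\beta(1-\delta^2)}{(\alpha^2+\beta)^2}.$$
Then $\alpha_{tt}=q^2\rho\alpha$.

Take $v,\varphi,s$ as in (3.1), with $\zeta=q^{-1}\alpha\sin y_2$. Thus $s=\alpha\cos y_2-b/a$. As direction and energy density of a plan, take
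$$\hat e=\frac{se+n}{\sqrt{1+s^2}},\qquad k=\tfrac12\rho(1+s^2),$$
and put $p=D=0$. Since $\zeta_{tt}+\partial_z(\rho s)=0$, we have $r_1=0$. Moreover,
$$\int\big(\tfrac12\zeta_t^2+k\big)\,dy_2=\frac{\alpha_t^2}{4q^2}+\frac{\rho(\alpha^2+\beta)}4=\frac{A^2}4 .$$
Differentiating in time shows that $k_t+\rho s\zeta_{tz}$ has zero $y_2$-mean. We can therefore solve
$$\partial_z\frac F{\sqrt{1+s^2}}=-(k_t+\rho s\zeta_{tz})$$
for a smooth $F$. This gives $r_2=0$, so we have a type II plan with zero defect on every interval $[0,L]$.

The phases $y_2$ and $\varphi$ have independent gradients. On their derived frame, each required conversion changes only the profile of a shear with phase $\varphi$, at fixed energy density. Proposition 5 supplies these conversions, so the plan can be run.

At $t=0$ we have
$$v=\delta A\sin y_2\,e,\qquad\varphi=y_1,\qquad k=\tfrac14A^2(1-\delta^2).$$
One further conversion lets us start from $v(0)+A\sqrt{1-\delta^2}\sin(\lambda y_1)e'$. As $L\to\infty$, we have $\alpha(L)\to\infty$, $v(L)\to A\sin y_2\,e$ and $k(L)\to0$, all uniformly. Using (4.2) and (2.1), with $L$ large and then $\tau$ small, we obtain
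$$\limsup_{\lambda\to\infty}c\big(A\sin(\lambda y_1)e',\,A\sin y_2\,e\big)\le2A\delta .$$
By Proposition 5, $A\sin y_1\,e'\to A\sin(\lambda y_1)e'$ for every $\lambda$. Let $\delta\to0$. ∎

In dimension at least three we need one more operation. It uses the exact solutions of [DM].

**Lemma 9.** *On a planar frame, let $W(\omega,\theta)\in L^2$ have zero $\theta$-mean and be orthogonal to the plane. Then $W(\omega,y_1)\to W(\omega,y_2)$.*

*Proof.* We may assume $W$ is smooth. For smooth mean-zero $h$, the field
$$\delta a^{-1}h(y_2)e+W(\omega,y_1-\delta t\,h(y_2))$$
solves the unforced Euler equations with zero pressure. Run it until $t=1/\delta$ and let $\delta\to0$. This gives $W(\omega,y_1)\to W(\omega,y_1-h(y_2))$.

Let $h(y_2)\to-y_2$ a.e. on $(-\pi,\pi)$. We obtain $W(\omega,y_1)\to W(\omega,y_1+y_2)$. Repeat the argument with the pair of phases $(y_1+y_2,-y_1)$. ∎

**Proposition 10 (exchange).** *On a frame with $r=d$, let*
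$$U=e(\omega)g(\omega,l\cdot y),\qquad V=e'(\omega)\tilde g(\omega,l'\cdot y)$$
*be shears with continuous $e,e'$, independent $l,l'$, and equal energy densities. Then $U\to V$.*

*Proof.* Fix $\delta>0$ and $\omega_0\in\Omega$, and put $e_0=e(\omega_0)$. Choose a unit vector $e_0'\perp\xi^{l'}(\omega_0)$ within $\delta$ of $e'(\omega_0)$ and not parallel to $e_0$. When $d=2$, the vector $e'(\omega_0)$ itself qualifies. In $\operatorname{span}(e_0,e_0')$, take unit vectors $n\perp e_0$ and $n'\perp e_0'$.

Choose independent $j,j'\in\mathbb Z^d$ so that $\xi^j(\omega_0)$ and $\xi^{j'}(\omega_0)$ are nearly parallel to $n$ and $n'$ respectively. If $\xi^l(\omega_0)\parallel n$, take $j=l$. Otherwise take $j$ independent of $l$. Treat $j'$ in the same way.

If these approximations are close enough, then on a neighborhood of $\omega_0$ there are continuous unit fields $e_1,e_2$ within $3\delta$ of $e$, and $e_1',e_2'$ within $3\delta$ of $e'$, such that
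$$e_1\perp\xi^l,\xi^j,\qquad e_1'\perp\xi^{l'},\xi^{j'},$$
$$e_2,e_2'\in\operatorname{span}(\xi^j,\xi^{j'}),\qquad e_2\perp\xi^j,\qquad e_2'\perp\xi^{j'}.$$
They are normalized orthogonal projections of $e_0$ and $e_0'$.

After multiplication by the indicator of this neighborhood, we have the chain
$$\begin{aligned}
U&\approx e_1g(l\cdot y)\to e_1g(j\cdot y)\approx e_2g(j\cdot y)\\
&\to e_2'\tilde g(j'\cdot y)\approx e_1'\tilde g(j'\cdot y)\to e_1'\tilde g(l'\cdot y)\approx V.
\end{aligned}$$
The middle arrow is Proposition 8. The other arrows are trivial or follow from Lemma 9. Each $\approx$ has $L^2_y$ error at most $6\delta\langle g^2\rangle^{1/2}(\omega)$.

Take a finite measurable partition of $\Omega$ subordinate to such neighborhoods, and apply Lemma 1 to each of the three arrows. The four remaining jumps give $c(U,V)\le24\delta\|U\|$. ∎

On the standard frame, it follows that **any two shears of equal norm can be joined at zero cost**. If their wave vectors are parallel, pass through a third shear.

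## 6. Realizing subsolutions

A *strict subsolution* on $[0,T]\times\mathbb T^d$ is a smooth triple $(v,p,R)$, with $R$ symmetric and positive definite, satisfying
$$\partial_tv+\operatorname{div}(v\otimes v+R)+\nabla p=0,\qquad\operatorname{div}v=0 .$$
Put $K(t)=\frac12\int\operatorname{tr}R\,dx$ and $\mathcal E(t)=\frac12\|v(t)\|^2+K(t)$. Then $\mathcal E'=K'+\int R:\nabla v\,dx$.

**Proposition 11.** *Let $(v,p,R)$ be a strict subsolution. Let $D$ be smooth with $\mathcal E'=-\int D\,dx$, and suppose $D>0$ or $D\equiv0$. Fix $\varepsilon>0$ and finitely many continuous functions $\chi_i(t,x)$.*

*For every sufficiently small $\nu>0$ if $D>0$, and for $\nu=0$ if $D\equiv0$, there is a smooth solution $u$ of (NS), with the same mean as $v$, such that $\int_0^T\|f\|\,dt<\varepsilon$ and:*

1. *$u(0)-v(0)$ is a shear of energy $K(0)$;*
2. *$\frac12\int_0^T\|u-v\|^2dt\le\int_0^TK\,dt+\varepsilon$ and $\frac12\|u(T)-v(T)\|^2\le K(T)+\varepsilon$;*
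3. *$\left|\iint(\nu|\nabla u|^2-D)\chi_i\right|<\varepsilon$ for each $i$.*

*Proof.* **Step 1: reduction to plans.** Unit vectors with rationally independent coordinates are dense in the sphere. By compactness, the range of $R$ lies in the interior of the cone generated by finitely many matrices $e_j\otimes e_j$, with each $e_j$ of this kind. As in Nash's decomposition, a partition of unity gives smooth positive coefficients. After normalization,
$$R=\sum_j2\alpha_j(t)k_j(t,x)\,e_j\otimes e_j,\qquad \alpha_j,k_j>0,\quad\sum_j\alpha_j=1,\quad\int k_j\,dx=K .$$

Divide $[0,T]$ into $n$ equal intervals. Divide each of them into parts whose lengths are proportional to the values of the $\alpha_j$ at its left endpoint. Set $e(t)=e_j$ on the $j$th parts.

Choose a smooth $k^\flat$ which at each time is a convex combination of the $k_j$ and the constant $K(t)$. Require that $k^\flat(0)=K(0)$, and that $k^\flat=k_j$ on the $j$th parts outside a set of times of total measure $1/n$.

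Put $R^\flat=2k^\flat e\otimes e$. By Riemann sums, $\int_0^t(R^\flat-R)\,dt'\to0$ with all spatial derivatives, uniformly in $t$, as $n\to\infty$. The same holds with a fixed smooth weight in the integral. With $\mathbb P$ the Leray projection, define
$$v^\sharp=v-\mathbb P\operatorname{div}\int_0^t(R^\flat-R)\,dt',$$
$$k=k^\flat+\int_0^t\!\!\int(R:\nabla v-R^\flat:\nabla v^\sharp)\,dx\,dt'.$$

Then $v^\sharp\to v$ with all spatial derivatives and $k-k^\flat\to0$, uniformly. In particular, $k>0$ for large $n$. Both $v^\sharp$ and $k$ are continuous in time and smooth on each closed part.

Since $k-k^\flat$ is constant in space, a suitable pressure gives
$$r_1=\operatorname{div}(v^\sharp\otimes v^\sharp-v\otimes v)\to0 .$$
Fix $n$ large. The function
$$h=(\partial_t+v^\sharp\cdot\nabla)k+2k\,e\otimes e:\nabla v^\sharp+D$$
has spatial mean $K'+\int R:\nabla v+\int D=0$. On each part, $e\cdot l\ne0$ for every nonzero $l\in\mathbb Z^d$. Truncating the Fourier series of $h$ therefore gives a smooth $F$ for which $r_2=h+e\cdot\nabla F$ is as small as we wish.

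Keeping $v^\sharp,k,F$ and the pressure fixed, replace each $e_j$ by a sufficiently close unit vector parallel to an integer vector. Choose a nonzero integer vector $l_j$ orthogonal to it. We now have finitely many consecutive type I plans, with arbitrarily small defects.

**Step 2: running the plans.** If $D>0$, fix one $\kappa$ suitable for all the plans and put $\lambda=\lfloor\sqrt{\kappa/\nu}\rfloor$. If $D\equiv0$, let $\lambda$ be a free large integer.

Choose $l_*\in\mathbb Z^d$ independent of each $l_j$, and a unit vector $e_*\perp l_*$. At the end $t_1$ of a step, $\nabla\varphi=l_j+O(\tau)$. For small $\tau$, the phases $\varphi$ and $l_*\cdot x$ can therefore be completed by linear phases to $d$ phases with independent gradients.

Proposition 10 on the derived frame, together with Lemma 6, converts $W^+$ into the wave $2\sqrt{k(t_1)}\sin\theta\,e_*$, with the phase transported from $l_*\cdot x$. A second application converts this into the starting wave of the next step. This also works where one plan ends and the next begins.

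At $t=0$, use only the second conversion, starting from
$$v(0)+2\sqrt{K(0)}\sin(\lambda l_*\cdot x)\,e_* .$$
This gives property 1. By (4.2), the total cost is arbitrarily small.

On the steps, Lemmas 2 and 7, with (2.1) and (4.1), give the weak limits
$$\tfrac12|u_\lambda-v^\sharp|^2\rightharpoonup k+O(\tau),\qquad\nu|\nabla u_\lambda|^2\rightharpoonup D+O(\tau).$$
The first also holds at time $T$. During conversions both densities are bounded, and conversions occupy total time $O(1/\lambda)$. Since $v^\sharp$ is close to $v$ and $\int k\,dx$ is close to $K$, properties 2 and 3 follow.

Finally, for each fixed $\nu$ and $\lambda$, remove the jumps as in §2. This changes the integrals above by arbitrarily little. ∎

## 7. From Young measures to subsolutions

We use the following consequence of the definition of $\mathcal F$. For $h\in\mathcal F$ and $\varepsilon>0$,
$$|h(a)-h(a')|\le\varepsilon(1+|a|^2)+C_{h,\varepsilon}|a-a'|^2. \tag{7.1}$$
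Thus perturbations tending to zero in $L^2_{t,x}$ do not change a generated Young measure. By separability, generation can be checked on countably many test functions, so diagonal arguments are available.

**Proposition 12.** *Assume (a) of Theorem A. There are strict subsolutions $(v_n,p_n,R_n)$ and smooth $D_n>0$, with $\mathcal E_n'=-\int D_n\,dx$, such that $v_n$ generates $Y$ and*
$$D_n\rightharpoonup\mathcal D,\qquad v_n(0)\to u_0\text{ in }L^2,\qquad K_n(0)\to0,\qquad\int_0^TK_n\,dt\to0 .$$
*If $\mathcal D=0$, one may instead take $D_n\equiv0$.*

*Proof.* **Step 1: mollification.** The barycenter $Y_t(a)$ has a weakly continuous representative with initial value $u_0$. Weak lower semicontinuity and (1.1) show that $\mathcal D$ has no mass at $t=0$.

Let $\rho_\ell(t,x)$ be a nonnegative mollifier supported in $0<t<\ell$, $|x|<\ell$, and put $\varsigma=1-\ell/T$. For $0\le t\le T$ define
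$$Y^\ell(h)(t,x)=\iint\rho_\ell(t'-\varsigma t,x'-x)\,Y_{t'}(h(\varsigma\,\cdot))(dx')\,dt',$$
$$D^\ell(t,x)=\varsigma^3\int\rho_\ell(t'-\varsigma t,x'-x)\,d\mathcal D(t',x').$$
The smooth fields $v=Y^\ell(a)$ and $S=Y^\ell(a\otimes a)$ satisfy
$$\partial_tv+\operatorname{div}S+\nabla p=0,\qquad\operatorname{div}v=0 \tag{7.2}$$
for a smooth $p$. Their energy $E^\ell=\frac12\int\operatorname{tr}S\,dx$ satisfies $E^\ell\le\frac12\|u_0\|^2$ and $(E^\ell)'=-\int D^\ell dx$. As $\ell\to0$,
$$Y^\ell(h)\rightharpoonup Y(h),\qquad D^\ell\rightharpoonup\mathcal D,\qquad Y^\ell(a)(0)\rightharpoonup u_0 .$$

**Step 2: finitely many atoms.** Fix $\ell$, a number $\delta\ll\ell$, and a finite subset of $\mathcal F$ containing $1$ and the components of $a$ and $a\otimes a$.

Take a fine finite partition of unity $\psi_i$ on the compactification of $\mathbb R^d$, and distinct points $a_i\in\mathbb Q^d$ with $\psi_i(a_i)>0$. As the partition becomes finer,
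$$\sum_ih(a_i)\Psi_i\to h\quad\text{in }\mathcal F,\qquad\text{where }\ \Psi_i(a)=\psi_i(a)\frac{1+|a|^2}{1+|a_i|^2}.$$
Take the functions $Y^\ell(\Psi_i)\ge0$, add a sufficiently small positive constant to each, and divide by their sum. We obtain smooth $\pi_i>0$ with $\sum\pi_i=1$ and
$$\Big|\sum_i\pi_ih(a_i)-Y^\ell(h)\Big|<\delta$$
for each of the chosen $h$.

**Step 3: separating the atoms.** We modify $(v,S,\pi)$ once for each pair $i<j$.

For $0<r<1$, let $\mathcal H(r,\cdot)$ be the convolution of $1_{[0,2\pi r]}$ with a narrow heat kernel on $\mathbb T$. It is smooth, takes values in $(0,1)$, and has mean $r$. The average $\langle\mathcal H(1-\mathcal H)\rangle$ is uniformly as small as we wish.

Choose a nonzero integer vector $l\perp a_i-a_j$. For a large integer $N$, put
$$q=(\pi_i+\pi_j)\,\mathcal H\Big(\frac{\pi_i}{\pi_i+\pi_j},\,Nl\cdot(x-ta_i)\Big)-\pi_i .$$
Replace $(\pi_i,\pi_j)$ by $(\pi_i+q,\pi_j-q)$, and set
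$$\hat v=q(a_i-a_j),\qquad\hat S=q(a_i\otimes a_i-a_j\otimes a_j).$$
The terms of order $N$ cancel in $\operatorname{div}\hat v$ and in $\hat f=\partial_t\hat v+\operatorname{div}\hat S$. So $q$, $\operatorname{div}\hat v$ and $\hat f$ are bounded and tend weakly to zero in $x$, uniformly in $t$, as $N\to\infty$.

Let $\mathcal R$ be the symmetric antidivergence of [DS]. It is a Fourier multiplier of order $-1$ with $\operatorname{div}\mathcal R\hat f=\hat f-\int\hat f$. Add $\mathbb P\hat v-\int\hat v$ to $v$, and $\hat S-\mathcal R\hat f$ to $S$. This preserves (7.2), with a new pressure. Since $\mathcal R$ and $\nabla\Delta^{-1}$ are compact from $L^\infty$ to $C^0$, these increments differ from $\hat v$ and $\hat S$ by $o(1)$ uniformly.

The modification makes $\iint\pi_i\pi_j$ arbitrarily small. The product for any other pair is affine in $q$, so its integral changes by $o(1)$.

After all pairs have been treated, put $b=\sum\pi_ia_i$. We have
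$$|v-b|+\Big|S-\sum\pi_ia_i\otimes a_i\Big|\le C\delta,\qquad\Big|\tfrac12\int\operatorname{tr}S\,dx-E^\ell\Big|\le C\delta \tag{7.3}$$
for all $t$, where $C$ depends only on $d$. Moreover, $v$ and the $\pi_i$ are as close as we wish to their original values in the weak topology, uniformly in $t$.

The function $\sum\pi_ih(a_i)-h(b)$ is continuous on the simplex of weights and vanishes at its vertices. Since $\iint\sum_{i<j}\pi_i\pi_j$ is arbitrarily small, this function is arbitrarily small in $L^1$. Also $\int|b|^2dx\le2E^\ell+C\delta$. By (7.1), $h(v)$ therefore approximates $Y^\ell(h)$ weakly, with an error that can be made to vanish with $\delta$.

**Step 4: the stress.** Since $\sum\pi_ia_i\otimes a_i\ge b\otimes b$, estimate (7.3) gives
$$S-v\otimes v+C'\delta(1+|b|^2)\,\mathrm{Id}\ge0$$
for a constant $C'$ depending only on $d$. Define $R$ by adding $\gamma(t)\mathrm{Id}$ to this matrix, with $\gamma$ chosen so that
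$$\mathcal E(t)=E^\ell(t)+\ell(1+T-t).$$
By (7.3), $\gamma>0$ when $\delta\ll\ell$. Multiples of the identity are absorbed by the pressure. So we have a strict subsolution, with $D=D^\ell+\ell$. If $\mathcal D=0$, we may instead prescribe the constant $\mathcal E=E^\ell+\ell$ and take $D=0$.

A diagonal choice gives a sequence for which $v_n$ generates $Y$, $D_n\rightharpoonup\mathcal D$ and $v_n(0)\rightharpoonup u_0$. It also satisfies
$$\int_0^T\mathcal E_n\,dt\to\int_0^TE\,dt,\qquad\limsup_n\mathcal E_n(0)\le\tfrac12\|u_0\|^2 .$$
Generation with $h=|a|^2$ now gives $\int K_n\,dt\to0$. Weak lower semicontinuity gives $K_n(0)\to0$ and $v_n(0)\to u_0$ strongly. ∎

## 8. Proofs of the main results

**Proof of Theorem A.** Assume (b). The energy equality bounds $u^\nu$ in $L^\infty_tL^2_x$ and gives
$$\tfrac12\|u^\nu(t)\|^2+\nu\int_0^t\|\nabla u^\nu\|^2dt'\to\tfrac12\|u_0\|^2$$
uniformly in $t$. Testing in time yields (1.1). Passing to the limit in the weak form of (NS) yields the rest of (a).

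Assume (a). Apply Proposition 11 to the $n$th subsolution of Proposition 12, with $\varepsilon=1/n$ and the first $n$ members of a countable dense family of test functions. Its conclusion holds for all $\nu\le\nu_n$, and we may arrange that $\nu_n$ decreases strictly to zero. For $\nu_{n+1}<\nu\le\nu_n$, let $u^\nu$ be the resulting solution.

Then $f^\nu\to0$ in $L^1_tL^2_x$. Property 1 gives $u^\nu(0)\to u_0$. Property 2 gives $u^\nu-v_n\to0$ in $L^2_{t,x}$, so $u^\nu$ generates $Y$ by (7.1). Property 3 and the energy bound give $\nu|\nabla u^\nu|^2\rightharpoonup\mathcal D$.

Prescribed initial data require only one more jump, of vanishing size. If $\mathcal D=0$, the inviscid alternatives in Propositions 11 and 12 prove the last assertion. ∎

**Proof of Corollary B.** Apply Theorem A with $Y=\delta_u$ and $\mathcal D=(-dE)\otimes dx$. Testing with $h=a$ and $h=|a|^2$ gives weak convergence and convergence of norms in $L^2_{t,x}$, hence strong convergence. Interpolate with the $L^\infty_tL^2_x$ bound. ∎

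**Proof of Theorem C.** Along a solution, $\frac d{dt}\bar u=\bar f$ and $|\frac d{dt}\sigma(u)|\le\|f-\bar f\|$ for a.e. $t$. This proves the lower bound.

A single jump of the stated size changes the mean of $u_0$ to $\bar u_1$ and rescales its fluctuation to norm $\sigma(u_1)$. If that fluctuation is zero, choose any smooth one of the required norm. It remains to join fields with equal mean and energy at arbitrarily small cost.

*Mean zero.* Let $w\neq0$ be smooth, divergence free and of mean zero. Let $z$ be a global Leray solution of the unforced equations, with viscosity $\alpha\in(0,1)$ and datum $w$. The energy inequality and the equation tested against $w$ give
$$\|z(t)-w\|^2\le2\int(w-z(t))\cdot w\,dx\le Ct,$$
with $C$ independent of $\alpha$.

Let a superscript $\ell$ denote the mollification of §7, with $\varsigma=1$. Put $v=z^\ell$ and
$$R=(z\otimes z)^\ell-v\otimes v-\alpha(\nabla v+\nabla v^T)+\frac1d\Big(\|w\|^2+2\ell-\int(|z|^2)^\ell dx\Big)\mathrm{Id}.$$
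We have $|\nabla v|\le C_\ell$ uniformly in $t$ and $\alpha$. So for $\alpha$ small, depending on $\ell$, this is a strict subsolution with constant energy $\frac12\|w\|^2+\ell$. Furthermore,
$$\|v(0)-w\|+K(0)\to0\qquad(\ell\to0).$$
Since $\int_0^\infty\|\nabla z\|^2dt<\infty$, Poincaré's inequality gives $\|v(T)\|\to0$ as $T\to\infty$.

Apply Proposition 11, with $D\equiv0$, to the time-reversed subsolution $(-v(T-t),R(T-t))$. Take $\ell$ small and then $T$ large. We obtain shears $U$ for which both $c(U,-w)$ and $\big|\|U\|-\|w\|\big|$ are arbitrarily small.

By Proposition 10 and continuity, $U\to-w$ for every shear $U$ with $\|U\|=\|w\|$. Time reversal gives $w\to-U$. Since $w$ was arbitrary, any two smooth mean-zero fields of equal norm can be joined at arbitrarily small cost, through a smooth steady shear.

*General mean.* If both fields have mean $\bar u$, join their fluctuations by a path $w(t,x)$ as above. The Galilean transform $\bar u+w(t,x-t\bar u)$ has the same cost and ends at a translate of $u_1$.

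Waiting at the intermediate shear costs nothing, so the total duration $T$ can be any sufficiently large number. By Dirichlet's approximation theorem, we can choose it so that $T\bar u$ is arbitrarily close to $2\pi\mathbb Z^d$. An arbitrarily small jump then reaches $u_1$. Removing the jumps completes the proof. ∎
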